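\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathcal E}
\newcommand{\Sh}{\mathcal S}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\begin{document}

\title{Nonlinear Landau damping of spatially inhomogeneous Vlasov--Poisson equilibria with chaotic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping near spatially inhomogeneous equilibria of the Vlasov--Poisson system on closed surfaces. The equilibrium field may be large. We require that the motion in this field be chaotic at the energies where the equilibrium varies and is perturbed. If the differential of the evolution has no undamped mode, then for perturbations small in a finite $C^k$ norm the field returns exponentially fast to its equilibrium value, and the distribution function converges weakly to a nearby equilibrium. For repulsive interactions we verify the hypotheses at every coupling strength, for all nonincreasing profiles whose transition layer lies in an open and dense subset of the energies with negatively curved Jacobi metric. Such equilibria exist for every metric on every closed oriented surface of genus at least two.
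\end{abstract}

\tableofcontents

\section{Introduction}

A collisionless plasma can relax although its dynamics is reversible. The distribution function develops finer and finer filaments, and the electric field, which only sees averages, settles down. This is Landau damping. Near spatially homogeneous equilibria on the flat torus, it was proved for the nonlinear Vlasov--Poisson system by Mouhot and Villani \cite{MV}, for analytic and Gevrey data (see also \cite{BMM}). Plasma echoes prevent a general extension of their theorem to Sobolev data \cite{Bed}. For homogeneous equilibria in the whole space see \cite{IPWW,IN}.

Much less is known when the equilibrium is inhomogeneous, so that it carries a field of its own and the orbits are bent by it. The nonlinear problem is then a long-standing one. When the orbits stay in a compact set, the results we know in the literature are either linear (see \cite{Des} for electrostatic equilibria, \cite{FHR} for the HMF model, \cite{HRSS} for gravitational ones) or valid for long but finite times \cite{CL}. The nonlinear stability of a repulsive point charge \cite{PW} relies on the escape of the particles to infinity.

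In these works the unperturbed motion is integrable. It has been argued in stellar dynamics that chaotic orbits should instead produce an exponentially fast relaxation \cite{MeV}. The closest rigorous result is due to Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}. On a manifold with Anosov geodesic flow, they prove exponential damping for small data of finite regularity, supported away from zero velocity. Their interaction kernel is smooth and their reference state is the vacuum. They leave open both the Poisson interaction and nonzero equilibria. A discrete time analogue, at weak coupling, is \cite{BLS}.

Our starting point is an idea of Castorrini, Galatolo and Tanzi \cite{CGT}, who deduce the stability of a fixed point of a self-consistent transfer operator from the spectrum of its differential, at any coupling strength. They split the evolution into a regularizing feedback and a sequential composition of linear transfer operators. The composition is estimated in a strong norm along the true orbit, and it is compared with the frozen operator only in a weak norm. We use the same splitting. Three new difficulties appear. The shear between energy levels makes strong norms grow, so no uniform Lasota--Yorke inequality is at hand. Every function of the energy is a neutral mode. Finally, the Poisson equation gains exactly the two derivatives that the transport loses.

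\textbf{Overview and main results}: Let $M$ be a closed surface, let $V$ be the potential of an equilibrium $\mu(|v|^2/2+V(x))$, and let $I$ be an interval of energies that supports $\mu'$ and the perturbation. We prove the following criterion.

\begin{center}
\emph{If the motion in the potential $V$ is Anosov and uniformly exponentially mixing at the energies near $I$, and the differential has no undamped mode, then $C^k$-small perturbations are damped exponentially fast (Theorem \ref{main}).}
\end{center}

In Section \ref{sec:appl} we remove the hypotheses on mixing and on the differential for a large class of equilibria (Corollary \ref{cor}). The potential $V$ is arbitrary, the repulsive coupling has any strength, and $\mu$ is any nonincreasing profile whose derivative is supported in an interval of good energies. The good energies are open and dense among those for which the Jacobi metric has negative curvature. These equilibria model a degenerate electron gas over a nonuniform ion background. In Section \ref{ex1} the background is prescribed up to a constant. In Section \ref{ex2} the metric is arbitrary and the chaos is produced by the equilibrium field. We do not treat dimensions above two, or perturbations that reach non-chaotic energies (see Remark \ref{limits}).

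The estimates that replace the Lasota--Yorke inequality are proved in Appendix \ref{app}. There we write the solution as a superposition of densities carried by Lagrangian graphs. This is in the spirit of the admissible leaves of \cite{GL} and of the multiphasic formulation of Vlasov equations \cite{BEH}.

\section{Differential of the Vlasov--Poisson evolution near an equilibrium}\label{sec:diff}

Let $M$ be a closed, connected, oriented surface of genus at least two, with a smooth metric $\mathsf g$. On $TM$ we use the Liouville measure $dz=dx\,dv$, and we write $\jb{q,\Psi}=\int q\Psi\,dz$ and $\pi_*q(x)=\int q(x,v)\,dv$. For a real number $t$ we put $\jb t=1+|t|$. The Vlasov--Poisson system is
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla\mathcal V\cdot\nabla_vf=0,\qquad -\Delta\mathcal V=\kappa(\pi_*f-\mathfrak n).
\end{equation}
Here $v\cdot\nabla_x$ is the geodesic vector field and $\mathfrak n\in C^\infty(M)$ is a fixed background. The coupling strength $\kappa\neq0$ is positive in the repulsive case.

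Given $V\in C^\infty(M)$, set
\[
\E=\tfrac12|v|^2+V(x),\qquad X=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad \Sh(I)=\{\E\in I\}.
\]
Let $\Phi_t$ be the flow of $X$ and $L_tq=q\circ\Phi_{-t}$ its transfer operator. For $E>\max V$ we identify the level $\{\E=E\}$ with the unit tangent bundle $SM$, by normalizing $v$, and we call $\Phi^E$ the restricted flow. By the Maupertuis principle, $X=2(E-V)X_E$ on this level, where $X_E$ generates the geodesic flow of the \emph{Jacobi metric} $\mathsf g_E=2(E-V)\mathsf g$.

Since $M$ is a surface, $dz=dE\,dm$, where $m$ is the standard measure on $SM$. Hence every $\Phi^E$ preserves $m$. Let $P$ denote the average with respect to $m$ on each level. Two consequences will be used. If $\psi(x)$ has zero mean on $M$, then $P\psi=0$. If $h$ is supported in $(\max V,\infty)$, then $\pi_*h(\E)=2\pi\int h$ is constant.

\paragraph{Standing assumptions.}
\begin{description}
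\item[(a)] (\textit{Equilibrium}) The profile $\mu\in C^\infty(\R)$ vanishes near $+\infty$, and $\mu'$ is supported in a compact interval $I\subset(\max V,\infty)$. The pair $f=\mu(\E)$, $\mathcal V=V$ solves \eqref{VP}.
\item[(b)] (\textit{Chaotic orbits}) There is a compact interval $I_*\subset(\max V,\infty)$, containing $I$ in its interior, such that $\Phi^E$ is Anosov for all $E\in I_*$. Moreover there are $C,\theta_0>0$ such that, for $E\in I_*$, $t\in\R$ and $a,b\in C^1(SM)$ with $\int a\,dm=0$,
\begin{equation}\label{mix0}
\Big|\int (a\circ\Phi^E_t)\,b\,dm\Big|\le Ce^{-\theta_0|t|}\|a\|_{C^1}\|b\|_{C^1}.
\end{equation}
\end{description}
We put $\Sh_*=\Sh(I_*)$. Norms of functions on $TM$ are taken on $\Sh_*$. Since $H^3(SM)\subset C^1(SM)$, interpolation of \eqref{mix0} with the trivial $L^2$ bound gives, with $\theta=\theta_0/6$,
\begin{equation}\label{mix}
\Big|\int (a\circ\Phi^E_t)\,b\,dm\Big|\le Ce^{-\theta|t|}\|a\|_{H^{1/2}}\|b\|_{H^{1/2}}\qquad\text{if }\int a\,dm=0 .
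\end{equation}

Write $f=\mu(\E)+g$ with $\int g\,dz=0$. Then $\mathcal V=V+\phi$ and
\begin{equation}\label{eqg}
\partial_tg+Xg=\mu'(\E)X\phi+\nabla\phi\cdot\nabla_vg,\qquad \phi=W\rho,\quad \rho=\pi_*g,
\end{equation}
where $W=\kappa(-\Delta)^{-1}$ acts on functions of zero mean. The differential of the evolution is thus generated by $-X+\mu'(\E)XW\pi_*$. As in \cite{CGT}, it is the sum of a transport and a regularizing feedback.

Our weak space $B_w$ consists of the elements of $H^{-1/2}(M)$ with zero mean, with norm $\|\cdot\|_w$. For a smooth $h$ with $h'$ supported in $I_*$, define
\[
G_h(t)\rho=\pi_*L_t\big(h'(\E)XW\rho\big).
\]
The linearized density solves a Volterra equation with kernel $G_\mu$. Apply \eqref{mix} on each level, with $a=XW\rho$ and a test function $b=\psi(x)\in H^{1/2}$. This gives
\begin{equation}\label{Gh}
\|G_h(t)\|_{w\to w}\le C|\kappa|\,e^{-\theta t}\|h'\|_{L^1}.
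\end{equation}
Therefore $\widehat G(\lambda)=\int_0^\infty e^{-\lambda t}G_\mu(t)\,dt$ is defined on the complexification of $B_w$ for $\operatorname{Re}\lambda>-\theta$. Our last assumption is a Penrose condition.
\begin{description}
\item[(c)] (\textit{No undamped mode}) $\mathrm{Id}-\widehat G(\lambda)$ is injective whenever $\operatorname{Re}\lambda\ge0$.
\end{description}

\begin{lemma}[Decay for the differential]\label{volterra}
Assume {\bf(a)}, {\bf(b)}, {\bf(c)}. For every small enough $\gamma>0$ there is $C$ with the following property. If $\rho,F\in C([0,t_*],B_w)$ satisfy $\rho(t)=F(t)+\int_0^tG_\mu(t-\tau)\rho(\tau)\,d\tau$, then
\[
\|e^{\gamma t}\rho\|_{L^2([0,t_*],B_w)}\le C\|e^{\gamma t}F\|_{L^2([0,t_*],B_w)} .
\]
\end{lemma}

\begin{proof}
The operator $G_\mu(t)$ is the composition of the compact map $W:B_w\to H^1$ with a strongly continuous family $H^1\to L^2$. So it is compact and norm continuous in $t$. Hence $\widehat G$ is holomorphic with compact values, and by the Riemann--Lebesgue lemma it tends to zero at infinity in $\operatorname{Re}\lambda\ge-\theta/2$. By {\bf(c)} and the Fredholm alternative, $(\mathrm{Id}-\widehat G)^{-1}$ is holomorphic and bounded on $\operatorname{Re}\lambda\ge-\gamma$ for small $\gamma$.

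Extend $F$ by zero and solve the equation on $[0,\infty)$. The solution grows at most exponentially, and its Laplace transform is $(\mathrm{Id}-\widehat G)^{-1}\widehat F$. The Paley--Wiener and Plancherel theorems give the claim.
\end{proof}

\subsection{Local exponential damping near an equilibrium}

\begin{definition}\label{def}
The equilibrium has \emph{local exponential damping of order $k$ on $I$} if there are $\varepsilon_0,\eta,C>0$ such that the following holds. Let $g_0$ be smooth and supported in $\Sh(I)$, with $\int g_0\,dz=0$ and $\varepsilon:=\|g_0\|_{C^k}\le\varepsilon_0$. Then the solution of \eqref{VP} with datum $\mu(\E)+g_0$ exists and is smooth for all $t\ge0$, and
\[
\|\mathcal V(t)-V\|_{C^{k+1}}\le C\varepsilon e^{-\eta t}.
\]
Moreover there is $h_\infty\in W^{1,1}(\R)$, supported in $I_*$, with $\int h_\infty=0$ and $\|h_\infty-Pg_0\|_{W^{1,1}}\le C\varepsilon^2$, such that for all $\Psi\in C^2(TM)$
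\[
|\jb{f(t)-(\mu+h_\infty)(\E),\Psi}|\le C\varepsilon e^{-\eta t}\|\Psi\|_{C^2}.
\]
\end{definition}
The limit $(\mu+h_\infty)(\E)$ is an equilibrium with the same potential $V$, because $\pi_*h_\infty(\E)=0$.

\begin{theorem}\label{main}
Under assumptions {\bf(a)}, {\bf(b)}, {\bf(c)}, the equilibrium has local exponential damping of order $k$ on $I$. The integer $k$ depends only on $\mathsf g$, $V$, $I_*$ and $\theta_0$.
\end{theorem}

The proof uses the following estimates, which are established in Appendix \ref{app}. They do not require {\bf(c)}.

\begin{proposition}\label{transport}
Assume {\bf(a)} and {\bf(b)}, and let $k\ge3$, $\eta>0$. There are $\varepsilon_1,C,n>0$ with the following property. Let $g$ be a smooth solution of \eqref{eqg} on $[0,t_*]$, with $g_0$ supported in $\Sh(I)$ and
\begin{equation}\label{adm}
\|\phi(t)\|_{C^{k+1}}\le\varepsilon_1e^{-\eta t}.
\end{equation}
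Put $\alpha=\|g_0\|_{C^k}+\int_0^{t_*}\|\phi(t)\|_{C^{k+1}}dt$. Then $g(t)$ is supported in $\Sh_*$, and the following hold for $t\le t_*$.
\begin{enumerate}
\item (Growth of the strong norm)
\[
\|\rho(t)\|_{W^{k,4}}\le C\alpha\jb t^n+C\alpha\int_0^t\jb{t-\tau}^n\|\phi(\tau)\|_{W^{k+2,4}}\,d\tau .
\]
\item (Loss of memory) Let $\chi\in C^\infty(M)$, $T\ge0$ and $q=L_T(\nabla\chi\cdot\nabla_vg(t))$. Then $\|\pi_*q\|_{L^\infty}\le C\alpha\jb{t+T}^n\|\chi\|_{C^4}$. If $P\Psi=0$, then
\[
|\jb{q,\Psi}|\le C\alpha\jb{t+T}^ne^{-\theta T/5}\|\chi\|_{C^4}\|\Psi\|_{C^2}.
\]
\item (Drift of the profile) Write $Pg(t)=h_t(\E)$. Then
\[
\|\partial_th_t'\|_{L^1}\le C\alpha\jb t^n\|\phi(t)\|_{C^3}.
\]
\end{enumerate}
In addition, for every integer $j\ge0$ there are $C_j,n_j$ such that
\begin{equation}\label{free}
\|\pi_*L_ta\|_{H^j}\le C_j\jb t^{n_j}\|a\|_{H^j}\qquad\text{for $t\ge0$ and $a$ supported in }\Sh(I).
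\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Smooth compactly supported data have a unique local smooth solution, which continues as long as $\|\phi\|_{C^2}$ stays bounded. This is the standard local theory: such a bound controls the support and the $C^1$ norm of $f$, and then the $H^s$ energy estimates are linear. So it suffices to prove a priori estimates on an interval $[0,t_*]$ of existence. The constants below do not depend on $t_*$ or $g_0$.

\emph{Step 1: parameters.} Choose $\Lambda>0$ such that the derivatives of $\Phi_T$ of order at most three are $O(e^{\Lambda T})$ on $\Sh_*$. Set
\[
\theta_1=\frac\theta5,\qquad \beta=\frac{\theta_1}{2(\theta_1+\Lambda)},
\]
and fix an integer $k\ge720/\beta$. Take $\gamma\le\theta_1/80$ as in Lemma \ref{volterra}. Since $W^{k+2,4}\subset C^{k+1,1/2}$, there is $\varkappa\in(0,1)$ such that $\|\phi\|_{C^{k+1}}\le C\|\phi\|_{L^2}^\varkappa\|\phi\|_{W^{k+2,4}}^{1-\varkappa}$. Put $\eta=\gamma\varkappa/2$ and
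\[
N_w=\sup_{t\le t_*}e^{\gamma t}\|\rho(t)\|_w,\quad N_s=\sup_{t\le t_*}e^{-\eta t}\|\rho(t)\|_{W^{k,4}},\quad N=\varepsilon+N_w+N_s.
\]
Thus the strong norm is allowed to grow slowly. Elliptic regularity gives
\begin{equation}\label{sub}
\|\phi(t)\|_{C^{k+1}}\le CN_w^\varkappa N_s^{1-\varkappa}e^{-\eta t}.
\end{equation}
Also $\|\phi\|_{C^4}\le C\|\rho\|_{H^4}\le C\|\rho\|_w^{1-\nu}\|\rho\|_{H^k}^\nu$ with $\nu=9/(2k+1)$. Since $2\nu\le\beta/80$ and $\eta\le\gamma$,
\begin{equation}\label{C4}
\|\phi(t)\|_{C^4}\le CNe^{-(1-\beta/80)\gamma t}\le CNe^{-3\gamma t/4}.
\end{equation}
We assume that $N\le N_*$ for a small constant $N_*$, and we shall prove $N\le C(\varepsilon+N^2)$. By \eqref{sub}, Proposition \ref{transport} applies, with $\alpha\le\varepsilon+CN_w^\varkappa N_s^{1-\varkappa}\le CN$.

\emph{Step 2: the strong norm.} Item 1 gives $N_s\le C\alpha+C\alpha N_s$, hence $N_s\le C\alpha$ if $N_*$ is small. By Young's inequality,
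\begin{equation}\label{Ns}
N_s\le C(\varepsilon+N_w).
\end{equation}

\emph{Step 3: weak convergence of $g$.} Write $g(t)=h_t(\E)+\tilde g(t)$. Item 3 and \eqref{C4} give
\begin{equation}\label{h}
\|\partial_th_t'\|_{L^1}\le CN^2e^{-\gamma t/2},\qquad \|h_t'\|_{L^1}\le CN.
\end{equation}
Duhamel's formula for the equilibrium flow reads
\begin{equation}\label{duh}
g(t)=L_tg_0+\int_0^tL_{t-\tau}\big(\mu'(\E)X\phi+\nabla\phi\cdot\nabla_vg\big)(\tau)\,d\tau.
\end{equation}
We have $\jb{\tilde g,\Psi}=\jb{g,\Psi-P\Psi}$, and $P$ is bounded on $C^2(\Sh_*)$. We apply \eqref{mix} to the first two terms of \eqref{duh} and item 2 to the last one. With \eqref{C4} this yields
\begin{equation}\label{gt}
|\jb{\tilde g(t),\Psi}|\le CNe^{-\gamma t/2}\|\Psi\|_{C^2}.
\end{equation}

\emph{Step 4: the quadratic remainder.} Applying $\pi_*$ to \eqref{duh} we get the Volterra equation of Lemma \ref{volterra}, with
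\begin{equation}\label{F}
F(t)=\pi_*L_tg_0+\int_0^tG_{h_\tau}(t-\tau)\rho(\tau)\,d\tau+\int_0^t\mathcal R(t,\tau)\,d\tau,
\end{equation}
where $\mathcal R(t,\tau)=\pi_*L_{t-\tau}\big(\nabla\phi(\tau)\cdot\nabla_v\tilde g(\tau)\big)$. Put $T=t-\tau$ and $K=N\|\phi(\tau)\|_{C^4}$. For $\psi\in C^3(M)$ we claim that
\begin{align}
\|\mathcal R\|_{L^2}&\le CK\jb t^n,\label{R0}\\
\Big|\int\mathcal R\psi\,dx\Big|&\le CK\jb t^ne^{-\theta_1T}\|\psi\|_{C^3},\label{R1}\\
\Big|\int\mathcal R\psi\,dx\Big|&\le CKe^{\Lambda T-\gamma\tau/2}\|\psi\|_{C^3}.\label{R2}
\end{align}
For the first two bounds, write $\mathcal R=\pi_*L_T(\nabla\phi\cdot\nabla_vg)-G_{h_\tau}(T)\rho(\tau)$. Since $\mathcal R$ has zero mean, we may suppose that $\psi$ has zero mean, so that $P\psi=0$. The first term is then controlled by item 2. The second is controlled by \eqref{Gh}, \eqref{h} and the obvious bound $\|G_h(T)\rho\|_{L^\infty}\le C\|h'\|_{L^1}\|\nabla\phi\|_{L^\infty}$. For \eqref{R2}, integrate by parts in $v$:
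\[
\int\mathcal R\psi\,dx=-\jb{\tilde g(\tau),\nabla\phi\cdot\nabla_v(\psi\circ\Phi_T)},
\]
and use \eqref{gt}.

Take the geometric mean of \eqref{R1} and \eqref{R2} with weights $1-\beta$ and $\beta$. As $H^5(M)\subset C^3(M)$,
\[
\|\mathcal R\|_{H^{-5}}\le CK\jb t^ne^{-\theta_1T/2-\beta\gamma\tau/2}.
\]
Interpolating with \eqref{R0} divides the exponents by ten. We absorb $\jb t^n\le\jb T^n\jb\tau^n$ by halving them once more. With \eqref{C4} we obtain
\begin{equation}\label{R}
\|\mathcal R(t,\tau)\|_w\le CN^2e^{-\theta_1(t-\tau)/40}\,e^{-(1+\beta/80)\gamma\tau}.
\end{equation}
The decay in $\tau$ is strictly faster than $e^{-\gamma\tau}$. This pays for the derivatives lost in \eqref{C4}.

\emph{Step 5: the weak norm.} Let $r(t)=e^{\gamma t}\|\rho(t)\|_w$. By \eqref{mix}, $\|\pi_*L_tg_0\|_w\le C\varepsilon e^{-\theta t}$. By \eqref{Gh} and \eqref{h}, $\|G_{h_\tau}(T)\|_{w\to w}\le CNe^{-\theta T}$. Together with \eqref{R} and Young's convolution inequality, this shows that the function $e^{\gamma t}\|F(t)\|_w$ is bounded by
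\[
C(\varepsilon+N\|r\|_{L^2}+N^2)
\]
both in $L^2([0,t_*])$ and in $L^\infty([0,t_*])$. For small $N_*$, Lemma \ref{volterra} gives $\|r\|_{L^2}\le C(\varepsilon+N^2)$. Returning to the Volterra equation and using Cauchy--Schwarz, we get $N_w\le C(\varepsilon+N^2)$. By \eqref{Ns}, $N\le C(\varepsilon+N^2)$.

The quantity $N$ is continuous in $t_*$ and is $O(\varepsilon)$ at $t_*=0$. So for small $\varepsilon$ we have $N\le C\varepsilon$ on the whole interval of existence. By \eqref{sub} the solution is global and the field decays as claimed. By \eqref{h}, $h_t$ converges in $W^{1,1}$ to some $h_\infty$, with error $O(\varepsilon^2e^{-\gamma t/2})$. Conservation of mass gives $\int h_\infty=0$. The weak convergence follows from \eqref{gt}.
\end{proof}

\subsection{Damping at weak coupling}

By \eqref{Gh}, $\|\widehat G(\lambda)\|_{w\to w}\le C|\kappa|\|\mu'\|_{L^1}$ for $\operatorname{Re}\lambda\ge0$. Hence {\bf(c)} is automatic when the feedback is small, whatever the size of $V$ and the shape of $\mu$.

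\begin{corollary}
Under {\bf(a)} and {\bf(b)}, if $|\kappa|\|\mu'\|_{L^1}$ is smaller than a positive constant depending on $\mathsf g$, $V$ and $I_*$, the equilibrium has local exponential damping on $I$.
\end{corollary}

\section{Application to strongly coupled plasmas}\label{sec:appl}

We now verify {\bf(b)} and {\bf(c)} without any smallness. We begin with the mixing. For nonconstant $V$ the flow $\Phi^E$ is a time change of a geodesic flow and need not be contact, so the theorem of Liverani \cite{Liv} used in the homogeneous case does not apply. We use instead the theorem of Tsujii and Zhang \cite{TZ}: \emph{a topologically mixing $C^\infty$ Anosov flow on a closed three-manifold is exponentially mixing, for H\"older observables, with respect to every equilibrium measure of a H\"older potential.} This includes an invariant smooth volume.

\begin{lemma}\label{baire}
Let $V\in C^\infty(M)$, and let $\mathcal A$ be the open set of energies $E>\max V$ for which $\Phi^E$ is Anosov. There is an open and dense subset $\mathcal G\subset\mathcal A$ such that {\bf(b)} holds for every compact interval $I\subset\mathcal G$.
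\end{lemma}

\begin{proof}
A volume preserving Anosov flow is either topologically mixing or a suspension of an Anosov diffeomorphism \cite{Pla}. In dimension three such a suspension has a solvable fundamental group. This is impossible for $SM$, since $\pi_1(SM)$ surjects onto $\pi_1(M)$. So \cite{TZ} applies to $\Phi^E$ for each $E\in\mathcal A$.

Let $\mathcal A_j$ be the set of $E\in\mathcal A$ for which \eqref{mix0} holds with $C=j$ and $\theta_0=1/j$. These sets increase and cover $\mathcal A$. They are closed in $\mathcal A$, because each correlation at a fixed time is continuous in $E$. By Baire's theorem the union $\mathcal G$ of their interiors is dense in $\mathcal A$. A compact subset of $\mathcal G$ lies in the interior of a single $\mathcal A_j$.
\end{proof}

The set $\mathcal A$ contains every energy for which $\mathsf g_E$ has negative curvature, since a time change of an Anosov flow is Anosov.

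The difficulty in {\bf(c)} is to exclude purely oscillating modes. We do this with three results from the literature.
\begin{itemize}
\item[(F1)] For a smooth Anosov vector field $X$, the resolvents $(\lambda\pm X)^{-1}$, defined for $\operatorname{Re}\lambda>0$, extend meromorphically to $\mathbb C$ as maps from smooth functions to distributions. Away from the poles, the wave front sets of their values lie in the dual unstable bundle for one sign and in the dual stable bundle for the other. These bundles meet only in the zero section \cite{FS,DZ}.
\item[(F2)] On a closed negatively curved surface with geodesic vector field $X_0$, let $u\in C^\infty(SM)$ solve $(X_0+ia)u=b$, where $a,b\in C^\infty(M)$ and $a$ is real. Then $u$ has finitely many Fourier modes in the angle. This is a special case of the finite degree theorem of \cite{GPSU} for skew-Hermitian Higgs fields.
\item[(F3)] In the same setting $X_0=\eta_++\eta_-$, where $\eta_\pm$ shifts the angular mode by $\pm1$ and is injective on the mode $\pm j$ for every $j\ge1$ \cite{GK}.
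\end{itemize}
The use of (F1) below follows Guillarmou's argument at frequency zero \cite{Gui}. We write $\mu_0=-\int\mu'$ for the value of $\mu$ below $I$, and $\lambda_1$ for the first nonzero eigenvalue of $-\Delta$.

\begin{proposition}\label{penrose}
Assume {\bf(a)} and {\bf(b)}. Suppose that $\mu'\le0$ and that $\mathsf g_E$ has negative curvature for some $E$ with $\mu'(E)<0$. Then {\bf(c)} holds for every $\kappa>0$. It also holds for $\kappa<0$ if $2\pi|\kappa|\mu_0<\lambda_1$.
\end{proposition}

\begin{proof}
Suppose that $\rho=\widehat G(\lambda)\rho$, with $\operatorname{Re}\lambda\ge0$ and $\rho\ne0$, and let $\phi=W\rho$.

\emph{The mode is smooth.} By \eqref{free}, $G_\mu(t):H^{j-1}\to H^j$ has polynomially bounded norm for each $j\ge0$. Interpolating halfway with \eqref{Gh}, we see that $G_\mu(t):H^{(2j-3)/4}\to H^{(2j-1)/4}$ decays exponentially. So $\widehat G(\lambda)$ is bounded between these spaces. Induction on $j$ shows that $\rho$ and $\phi$ are smooth.

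\emph{The dispersion relation.} Put
\[
c_E(t)=\int_{SM}(\phi\circ\Phi^E_{-t})\,\bar\phi\,dm,\qquad c(t)=-\int\mu'(E)\,c_E(t)\,dE.
\]
Each $c_E$ is positive definite. It is even, by the symmetry $v\mapsto-v$, and it decays exponentially, uniformly in $E$. Hence $c_E(t)=\int e^{i\omega t}s_E(\omega)\,d\omega$, where $s_E\ge0$ is even and jointly continuous in $(E,\omega)$. The spectral density of $c$ is $s=-\int\mu'(E)s_E\,dE$, and $c(0)=2\pi\mu_0\|\phi\|_{L^2}^2>0$.

We have $\int(G_\mu(t)\rho)\bar\phi\,dx=c'(t)$. Pairing $\rho=\widehat G(\lambda)\rho$ with $\bar\phi$ therefore gives
\begin{equation}\label{disp}
\kappa^{-1}\|\nabla\phi\|_{L^2}^2+d(\lambda)=0,\qquad d(\lambda):=c(0)-\lambda\int_0^\infty e^{-\lambda t}c(t)\,dt.
\end{equation}
For $\operatorname{Re}\lambda>0$,
\[
d(\lambda)=\int\frac{\omega^2}{\lambda^2+\omega^2}\,s(\omega)\,d\omega,
\]
which is real only if $\lambda$ is real. For real $\lambda\ge0$ we have $0\le d(\lambda)\le c(0)$, and this contradicts \eqref{disp} under either hypothesis on $\kappa$.

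\emph{Oscillating modes.} It remains to consider $\lambda=i\omega$ with $\omega\neq0$ real. Then $\operatorname{Im}d=-\pi\omega s(\omega)$, so $s(\omega)=0$. Thus $s_E(\omega)=0$ whenever $\mu'(E)<0$. Fix such an $E$ with $\mathsf g_E$ negatively curved, and work on this level.

The Hermitian form $(a,b)\mapsto\int_\R e^{-i\omega t}\int(L_ta)\bar b\,dm\,dt$ is nonnegative on smooth functions of zero mean, and it vanishes at $(\phi,\phi)$. By Cauchy--Schwarz, $\int_\R e^{-i\omega t}L_t\phi\,dt=0$ as a distribution. Hence
\[
u:=\int_0^\infty e^{-i\omega t}L_t\phi\,dt=-\int_{-\infty}^0e^{-i\omega t}L_t\phi\,dt .
\]
By exponential mixing, the two resolvents have no pole at $\pm i\omega$. By (F1), $u$ has empty wave front set, so it is smooth. It solves $(X+i\omega)u=\phi$, that is,
\[
\Big(X_E+\frac{i\omega}{2(E-V)}\Big)u=\frac{\phi}{2(E-V)} .
\]
By (F2), $u$ has finitely many modes. If its modes lie in $[-j,j]$ with $j\ge1$, the modes $\pm(j+1)$ of the equation give $\eta_\pm u_{\pm j}=0$, so $u_{\pm j}=0$ by (F3). Therefore $u$ depends only on $x$, and the modes $\pm1$ give $du=0$. Then $\phi=i\omega u$ is constant, hence zero. This is a contradiction.
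\end{proof}

Any $V$ and $\mu$ define an equilibrium, for the background
\begin{equation}\label{back}
\mathfrak n=\pi_*\mu(\E)+\kappa^{-1}\Delta V .
\end{equation}
Combining Theorem \ref{main}, Lemma \ref{baire} and Proposition \ref{penrose} we get a statement with no hypothesis on mixing or on the spectrum.

\begin{corollary}\label{cor}
Let $\mathsf g$ be any smooth metric on $M$ and $V$ any smooth function. Among the energies $E>\max V$ for which $2(E-V)\mathsf g$ has negative curvature, there is an open and dense set $\mathcal G_-$ with the following property. For every compact interval $I\subset\mathcal G_-$ there is $k$ such that, for every $\kappa>0$ and every smooth nonincreasing $\mu$ that vanishes near $+\infty$ and has $\mu'$ supported in $I$, the equilibrium $\mu(\E)$ with background \eqref{back} has local exponential damping of order $k$ on $I$.
\end{corollary}

We end with two families of examples. In both, $\mu$ decreases from $\mu_0>0$ to $0$, and we call $E_F=-\mu_0^{-1}\int E\mu'(E)\,dE$ its Fermi energy. An integration by parts gives
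\begin{equation}\label{TF}
\pi_*\mu(\E)=2\pi\mu_0(E_F-V).
\end{equation}
So the density is inhomogeneous as soon as $V$ is not constant.

\subsection{An example with a prescribed ion background}\label{ex1}

Suppose that $\mathsf g$ has curvature $K_{\mathsf g}<0$. Fix $\kappa,\mu_0>0$ and a nonconstant $\mathfrak n_0\in C^\infty(M)$, all of arbitrary size. Set
\[
V=-\kappa(-\Delta+2\pi\kappa\mu_0)^{-1}\mathfrak n_0 .
\]
This potential is not constant. By \eqref{TF}, $\mu(\E)$ is an equilibrium for the background $\mathfrak n=\mathfrak n_0+2\pi\mu_0E_F$. The curvature of $\mathsf g_E$ has the sign of $K_{\mathsf g}-\frac12\Delta\log(E-V)$, which is negative for all large $E$. Corollary \ref{cor} gives the following.

\begin{proposition}
There is an open and dense set of values of $E_F$ in a half line $(E_0,\infty)$ for which the background $\mathfrak n_0+2\pi\mu_0E_F$ is positive and the following holds. On every short enough interval $I$ around $E_F$, all nonincreasing profiles with height $\mu_0$, Fermi energy $E_F$ and $\mu'$ supported in $I$ have local exponential damping.
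\end{proposition}

\subsection{An example where the field creates the chaos}\label{ex2}

Now let $\mathsf g$ be any metric of nonconstant curvature. Its geodesic flow may have stable periodic orbits and need not be ergodic. By uniformization, $e^{2\varphi}\mathsf g$ has curvature $-1$ for some nonconstant $\varphi\in C^\infty(M)$. Take $V=-e^{2\varphi}/2$. Then $\mathsf g_E$ is negatively curved for $E$ near $0$, so $\mathcal G_-$ contains intervals arbitrarily close to $0$. By \eqref{back} and \eqref{TF}, the background is positive when $\kappa\mu_0$ is large. This proves the following.

\begin{proposition}
For every metric of nonconstant curvature on $M$ and every $\kappa>0$, there is a smooth positive background for which \eqref{VP} has an equilibrium with nonzero field and local exponential damping.
\end{proposition}

\begin{remark}\label{limits}
We do not know whether the set $\mathcal G$ in Lemma \ref{baire} is always all of $\mathcal A$. This would follow from a locally uniform version of \cite{TZ}. For constant $V$ it is true by rescaling, and Theorem \ref{main} then covers, on surfaces, the Poisson interaction left open in \cite{CHR}. The dimension enters our argument in two essential ways: through \cite{TZ}, and through the identity $dz=dE\,dm$, which forces the limiting potential to be $V$ itself. In higher dimension the limiting potential would depend on the perturbation.
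\end{remark}

\appendix

\section{Polynomial bounds and loss of memory for transport by a decaying field}\label{app}

In this section we prove Proposition \ref{transport}. The constants $C$ and $n$ may change from line to line. We write $R$ for the curvature tensor, $R_v=R(\cdot,v)v$, and $\Pi$ for the orthogonal projection onto $v^\perp$. A prime denotes the covariant derivative along a trajectory.

\begin{lemma}\label{subsol}
There are $c_0>0$ and a smooth field $A(x,v)$ of symmetric endomorphisms of $T_xM$, defined on $\Sh_*$, such that
\[
Av=-\nabla V,\qquad \nabla_XA+A^2+R_v+\nabla^2V\le-c_0\Pi .
\]
\end{lemma}

\begin{proof}
The weak stable and weak unstable bundles of $\Phi^E$ are those of the geodesic flow of $\mathsf g_E$, which is Anosov. By Klingenberg's theorem \cite{Kli}, these bundles are transverse to the fibres. They are Lagrangian and contain $X$. So they are the graphs of symmetric endomorphisms $U^\pm$, continuous on $\Sh_*$, with
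\[
U^\pm v=-\nabla V,\qquad \nabla_XU^\pm+(U^\pm)^2+R_v+\nabla^2V=0 .
\]
The two bundles meet only along $X$, so the kernel of $U^+-U^-$ is $\R v$. For $A=(U^++U^-)/2$, the expression in the statement equals $-(U^+-U^-)^2/4$. This proves the inequality, except that $A$ may not be smooth.

The symmetric fields with $Av=-\nabla V$ are those of the form $A_0+\zeta\Pi$, where $A_0$ is a fixed smooth one and $\zeta$ is a scalar function. For any of them, differentiating $Av=-\nabla V$ along $X$ shows that $\nabla_XA+A^2+R_v+\nabla^2V$ annihilates $v$. It is thus a multiple of $\Pi$, with a coefficient depending continuously on $(\zeta,X\zeta)$. It suffices therefore to approximate $\zeta$ and $X\zeta$ uniformly, using a smooth function. To do so, mollify $\zeta$ along the flow over a short time interval. Then, keeping the mollifier fixed, replace $\zeta$ by a smooth uniform approximation.
\end{proof}

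Let $\phi$ satisfy \eqref{adm}; the case $\phi=0$ is allowed. Let $Z_{t,s}$ send a point at time $t$ to its position at time $s$, for the motion in the potential $V+\phi$. This map preserves $dz$ and changes $\E$ by at most $C\varepsilon_1/\eta$.

A \emph{sheet} is a graph $\{v=\nabla\sigma(x)\}$ over a disc $D\subset M$. We let it move from a time $s\ge0$ on, and we write $x_t(y)$, $u_t(y)$ for the position and velocity of the trajectory that starts above $y\in D$. As long as $x_t$ is a local diffeomorphism, the moving sheet is locally a graph $u=\nabla\sigma$, where
\begin{equation}\label{HJ}
\partial_t\sigma+\tfrac12|\nabla\sigma|^2+V+\phi=0 .
\end{equation}
Functions on the sheet are differentiated as locally defined functions on $M$. The Hessian $U=\nabla^2\sigma$ satisfies
\begin{equation}\label{ric}
U'+U^2+R_u+\nabla^2(V+\phi)=0,
\end{equation}
and the Jacobi fields $J=Dx_t\,J(s)$ of the sheet satisfy $J'=UJ$.

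\begin{lemma}\label{geom}
There is $c_1>0$ such that the following holds for $c\in\{c_1,2c_1\}$ and small $\varepsilon_1$. Suppose that a sheet moves within $\Sh_*$, that $|U|\le C$ at time $s$, and that
\begin{equation}\label{cone}
U-A>\frac{c}{\jb t\,|u|^2}\,\mathrm{Id}
\end{equation}
at $t=s$. Then for all $t\ge s$ the map $x_t$ is a local diffeomorphism, $U$ is uniformly bounded, and \eqref{cone} holds. Moreover
\begin{equation}\label{backward}
|J(\tau)|\le C\jb{t-\tau}^{1/2}|J(t)|\qquad(s\le\tau\le t).
\end{equation}
\end{lemma}

\begin{proof}
Put $Q=(U-A)J\cdot J$, $\ell=|J|^2/|u|^2$ and $\epsilon(t)=\varepsilon_1e^{-\eta t}$. By \eqref{ric} and Lemma \ref{subsol},
\begin{equation}\label{Q}
Q'=|(U-A)J|^2-\big(A'+A^2+R_u+\nabla^2(V+\phi)\big)J\cdot J\ge c_0|\Pi J|^2-C\epsilon|J|^2.
\end{equation}
Next, $u'=Au-\nabla\phi$. The quadratic form $J\mapsto AJ\cdot J-|J|^2(Au\cdot u)/|u|^2$ vanishes at $J=u$, so it is $O(|\Pi J||J|)$. Hence
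\begin{equation}\label{ell}
\ell'=2Q/|u|^2+O(|\Pi J||J|+\epsilon|J|^2).
\end{equation}
Condition \eqref{cone} says that $Q>\varrho\ell$ for all $J\neq0$, where $\varrho=c/\jb t$. Suppose that $Q=\varrho\ell$ for some $J$ at a first time. Using $\varrho'=-\varrho^2/c$, at that time we have
\[
(Q-\varrho\ell)'\ge c_0|\Pi J|^2-C\varrho|\Pi J||J|+\Big(\frac{\varrho^2}c-C\varrho^2-C\epsilon\Big)\ell\ge\Big(\frac{\varrho^2}c-C_1\varrho^2-C_1\epsilon\Big)\ell .
\]
This is positive if $c_1\le1/(4C_1)$ and $C_1\epsilon(t)<c_1/(2\jb t^2)$ for all $t$, a contradiction. So \eqref{cone} persists and $U$ is bounded below. By \eqref{ric}, the largest eigenvalue $\lambda$ of $U$ satisfies $\lambda'\le-\lambda^2+C$, so $U$ is also bounded above. Since $J'=UJ$, no Jacobi field of the sheet vanishes, and $x_t$ remains a local diffeomorphism.

Now $|J|^2\le C\jb tQ$, so \eqref{Q} gives $Q'\ge c_0|\Pi J|^2-C\epsilon\jb tQ$. As $\epsilon\jb t$ is integrable, Gr\"onwall's lemma yields
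\[
Q(\tau)+\int_\tau^t|\Pi J|^2\le CQ(t)\le C|J(t)|^2 .
\]
Since $Q\ge0$, \eqref{ell} gives $(\sqrt\ell)'\ge-C|\Pi J|-C\epsilon\jb t^{1/2}\sqrt Q$. Integrating and using Cauchy--Schwarz, we obtain \eqref{backward}.
\end{proof}

Let $\D=\partial_t+\mathrm{Lie}_u$. If $S$ is a covariant tensor of order $j$, then $S(J_1,\dots,J_j)'=(\D S)(J_1,\dots,J_j)$. So \eqref{backward} gives, along each trajectory,
\begin{equation}\label{T}
|S(t)|\le C\jb{t-s}^{j/2}|S(s)|+C\int_s^t\jb{t-\tau}^{j/2}|\D S(\tau)|\,d\tau .
\end{equation}
We also use the standard commutation formula
\[
(\D\nabla S-\nabla\D S)(e,e_1,\dots,e_j)=-\sum_iS\big(e_1,\dots,(\nabla_eU)e_i+R(u,e)e_i,\dots,e_j\big).
\]
For a function $\xi$ and $j\ge1$ it implies, by induction,
\begin{equation}\label{comm}
|\D\nabla^j\xi|\le|\nabla^j\D\xi|+C\sum_{l=1}^{j+1}|\nabla^l\sigma|\sum_{1\le i<j}|\nabla^i\xi| .
\end{equation}
By \eqref{ric}, $\D U=U'+2U^2=U^2-R_u-\nabla^2(V+\phi)$. When we apply the commutation formula to $S=U$, the two terms containing $\nabla U$ cancel $\nabla(U^2)$. Thus $\D\nabla^3\sigma+\nabla^3(V+\phi)$ is a quadratic expression in $u$ and $U$, with coefficients $R$ and $\nabla R$. Commuting further derivatives, we get for $j\ge3$
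\begin{equation}\label{comms}
|\D\nabla^j\sigma|\le|\nabla^j(V+\phi)|+C\Big(1+\sum_{1\le i<j}|\nabla^i\sigma|\Big)^2 .
\end{equation}

\medskip
\begin{proof}[Proof of Proposition \ref{transport}]
\emph{Decomposition into sheets.} Integrating \eqref{eqg} along the true trajectories gives
\[
g(t)=g_0\circ Z_{t,0}+\int_0^ta_s\circ Z_{t,s}\,ds,\qquad a_s=\mu'(\E)X\phi(s).
\]
Here $a_s$ is supported in $\Sh(I)$ and $\|a_s\|_{C^k}\le C\|\phi(s)\|_{C^{k+1}}$. So it suffices to estimate $q_t=a\circ Z_{t,s}$, for a smooth $a$ supported in $\Sh(I)$, with $\|a\|_{C^k}$ in place of $\alpha$.

Given $(x_0,v_0)\in\Sh(I)$, choose $\sigma^0$ with $\nabla\sigma^0(x_0)=v_0$ and $\nabla^2\sigma^0(x_0)=A(x_0,v_0)+2\,\mathrm{Id}$. In coordinates $y$ on a small disc $D$ around $x_0$, put $\sigma^p=\sigma^0+p\cdot y$ for small $p\in\R^2$. These sheets satisfy $U-A\ge\mathrm{Id}$. They foliate a small neighbourhood $O$ of $(x_0,v_0)$, on which $dz=dy\,dp$. By a fixed finite partition of unity we may assume that $a$ is supported in $O$. If the sets $O$ and the constants $c_1,\varepsilon_1$ are small, the moving sheets stay in a fixed compact subset of the interior of $\Sh_*$, and Lemma \ref{geom} applies with $c=2c_1$.

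On each sheet, extend $a$ as a constant along trajectories, and define $w>0$ by $dy=w\,x_t^*(dx)$. Then
\[
\D a=0,\qquad \D\log w=-\Delta\sigma .
\]
With $b=aw$, for every function $\Theta$ and almost every $x$,
\begin{equation}\label{rep}
\int q_t\,\Theta\,dv=\int dp\sum_{y\in x_t^{-1}(x)}b(y)\,\Theta(x,u_t(y)).
\end{equation}
The same formula for the indicator function of $O$ gives, when $\Theta\ge0$,
\begin{equation}\label{maj}
\int dp\sum_{y\in x_t^{-1}(x)}w(y)\,\Theta(x,u_t(y))\le\int 1_{\Sh_*}\Theta\,dv .
\end{equation}
Since $b$ has compact support in $D$, we can differentiate \eqref{rep} in $x$ term by term. By \eqref{maj}, pointwise bounds on the sheets relative to $w$ then become bounds on $q_t$.

\emph{Proof of item 1.} Use \eqref{T}, \eqref{comms} and \eqref{adm}, by induction on $j$. We get $|\nabla^j\sigma|\le C\jb t^n$ for $1\le j\le k+1$, and
\[
|\nabla^{k+2}\sigma|\le C\jb t^n+C\int_s^t\jb{t-\tau}^n|\nabla^{k+2}\phi(\tau,x_\tau)|\,d\tau .
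\]
Then \eqref{T} and \eqref{comm} give $|\nabla^j\log w|\le C\jb t^n$ for $1\le j\le k-1$. They also show that $\nabla^k\log w$ satisfies a bound of the same form as $\nabla^{k+2}\sigma$, and that $|\nabla^ja|\le C\jb t^n|a|_j$ for $j\le k$. Here $|a|_j$ is the sum of the norms of the derivatives of $a$ up to order $j$ at the starting point of the trajectory. Therefore
\begin{align}
|\nabla^jb|&\le C\jb t^n|a|_j\,w\qquad(j\le k-1),\label{b}\\
|\nabla^kb|&\le C\jb t^n|a|_k\,w+C|a|\,w\int_s^t\jb{t-\tau}^n|\nabla^{k+2}\phi(\tau,x_\tau)|\,d\tau .\notag
\end{align}
Insert these bounds in \eqref{rep} with $\Theta=1$, and use \eqref{maj}. The last term produces the velocity integral of $|\nabla^{k+2}\phi(\tau)|\circ Z_{t,\tau}$ over a part of $\Sh_*$. By H\"older's inequality and the invariance of $dz$, its norm in $L^4(M)$ is at most $C\|\nabla^{k+2}\phi(\tau)\|_{L^4}$. This proves item 1.

When $\phi=0$, the bound \eqref{b} holds for every $j$. The same argument in $L^2$ proves \eqref{free}.

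\emph{Proof of item 2.} For a function $\chi$ on $M$, define the \emph{kick} $K_\chi q(x,v)=q(x,v-\nabla\chi(x))$. It preserves $dz$, replaces $\sigma$ by $\sigma+\chi$, and leaves $a$ and $w$ unchanged. Let $\|\chi_1\|_{C^4},\|\chi_2\|_{C^4}\le1$ and
\[
\mathcal F(r_1,r_2)=\jb{L_TK_{r_1\chi_1+r_2\chi_2}q_t,\Psi},\qquad |r_1|,|r_2|\le c_2/\jb t .
\]
If $c_2$ is small, the kicked sheets lie in $\Sh_*$ and satisfy \eqref{cone} with $c=c_1$. We let them move during $[t,t+T]$ in the potential $V$. Then Lemma \ref{geom}, \eqref{rep} and \eqref{maj} apply to them.

Denote by subscripts the derivatives in $r_1,r_2$ at fixed $x$. Differentiating \eqref{HJ} gives
\[
\D\sigma_i=0,\qquad \D\sigma_{12}=-\nabla\sigma_1\cdot\nabla\sigma_2,
\]
with initial values $\sigma_i=\chi_i$ and $\sigma_{12}=0$. For $\xi=a$ or $\xi=\log w$, write $\D\xi=\Xi$, where $\Xi$ is $0$ or $-\Delta\sigma$. Then, with zero initial values,
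\begin{align*}
\D\xi_i&=\Xi_i-\nabla\sigma_i\cdot\nabla\xi,\\
\D\xi_{12}&=\Xi_{12}-\nabla\sigma_{12}\cdot\nabla\xi-\nabla\sigma_1\cdot\nabla\xi_2-\nabla\sigma_2\cdot\nabla\xi_1 .
\end{align*}
By \eqref{T}, \eqref{comm} and \eqref{comms} we bound successively four derivatives of $\sigma$, three of $\sigma_i$, two of $\sigma_{12}$, two of $\xi$, one of $\xi_i$, and $\xi_{12}$. Each bound is $C\jb{t+T}^n$, multiplied by $\|a\|_{C^2}$ when $\xi=a$. Differentiating \eqref{rep} in the parameters and using \eqref{maj}, we obtain
\begin{equation}\label{F12}
|\partial_1\partial_2\mathcal F|\le C\jb{t+T}^n\|a\|_{C^2}\|\Psi\|_{C^2}.
\end{equation}
If $\Psi=\psi(x)$, no derivative falls on $\Psi$, and $|\partial_1\mathcal F|\le C\jb{t+T}^n\|a\|_{C^2}\|\psi\|_{L^1}$. Since
\[
\partial_1\mathcal F(0,r_2)=-\jb{L_T(\nabla\chi_1\cdot\nabla_vK_{r_2\chi_2}q_t),\Psi},
\]
the case $r_2=0$ gives the $L^\infty$ bound in item 2.

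For the decay we thicken the sheets, a device that goes back to Margulis. By Nash's theorem, embed $M$ isometrically in some $\R^l$. For $\mathsf e\in\R^l$, the gradient on $M$ of the function $\chi_{\mathsf e}(x)=\mathsf e\cdot x$ is the orthogonal projection of $\mathsf e$ on $T_xM$. Let $q^\delta$ be the average of $K_{\delta\chi_{\mathsf e}}q_t$ with respect to a smooth radial probability density in $\mathsf e$, supported where $\|\chi_{\mathsf e}\|_{C^4}\le1$. Then $q^\delta$ is the convolution of $q_t$, in each fibre, with a kernel $\delta^{-2}\vartheta(|v|^2/\delta^2)$, where $\vartheta$ is smooth and compactly supported. By \eqref{rep}, \eqref{maj} and \eqref{b},
\[
\|q^\delta\|_{C^2}\le C\delta^{-4}\jb t^n\|a\|_{C^2}.
\]
Suppose that $P\Psi=0$ and $\delta\le c_2/\jb t$. We estimate the contribution of $q_t-q^\delta$ by \eqref{F12} and that of $q^\delta$ by \eqref{mix}:
\[
|\jb{L_T(\nabla\chi_1\cdot\nabla_vq_t),\Psi}|\le C\jb{t+T}^n\big(\delta+\delta^{-4}e^{-\theta T}\big)\|a\|_{C^2}\|\Psi\|_{C^2}.
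\]
The choice $\delta=c_2\jb t^{-1}e^{-\theta T/5}$ completes the proof of item 2.

\emph{Proof of item 3.} Let $\zeta\in C_c^\infty(\R)$, and test \eqref{eqg} against $\zeta'(\E)$. The term $\mu'(\E)X\phi$ is odd in $v$ and does not contribute. After integrating by parts on both sides,
\[
m(SM)\int\partial_th_t'\,\zeta\,dE=\jb{g(t),(v\cdot\nabla\phi)\,\zeta''(\E)} .
\]
On a sheet, the energy $e=\E(x,u)$ has gradient $Uu+\nabla V=(U-A)u$. By \eqref{cone}, $u\cdot\nabla e\ge2c_1/\jb t$. Hence the vector field $Y=u/(u\cdot\nabla e)$ satisfies $Ye=1$, and its $C^2$ norm is at most $C\jb t^n$. Writing $\zeta''(e)=YY\zeta(e)$ and integrating twice by parts on the sheet,
\[
\int b\,(u\cdot\nabla\phi)\,\zeta''(e)\,dx=\int\zeta(e)\operatorname{div}\big(Y\operatorname{div}(Yb\,u\cdot\nabla\phi)\big)\,dx .
\]
By \eqref{b}, the last integrand is at most $C\jb t^n\|a\|_{C^2}\|\phi\|_{C^3}\|\zeta\|_{L^\infty}\,w$. Integrating in $p$ and taking the supremum over $\|\zeta\|_{L^\infty}\le1$ proves item 3.
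\end{proof}

\begin{thebibliography}{99}
\bibitem{BLS} W. Bahsoun, C. Liverani, F. M. S\'elley, Globally coupled Anosov diffeomorphisms: statistical properties, \emph{Comm. Math. Phys.} 400 (2023).
\bibitem{BEH} A. Baradat, L. Ertzbischoff, D. Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.
\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, \emph{Tunis. J. Math.} 3 (2021).
\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts and Gevrey regularity, \emph{Ann. PDE} 2 (2016).
\bibitem{CGT} R. Castorrini, S. Galatolo, M. Tanzi, The differential of self-consistent transfer operators and the local convergence to equilibrium of mean field strongly coupled dynamical systems, arXiv preprint (2024).
\bibitem{CL} S. Chaturvedi, J. Luk, Linear and nonlinear phase mixing for the gravitational Vlasov--Poisson system under an external Kepler potential, arXiv preprint (2024).
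\bibitem{CHR} Y. Chaubet, D. Han-Kwan, G. Rivi\`ere, Nonlinear chaotic Vlasov equations, arXiv:2407.04426.
\bibitem{Des} B. Despr\'es, Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states, \emph{Ann. Henri Poincar\'e} 20 (2019).
\bibitem{DZ} S. Dyatlov, M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{FHR} E. Faou, R. Horsin, F. Rousset, On linear damping around inhomogeneous stationary states of the Vlasov-HMF model, arXiv:2105.02484.
\bibitem{FS} F. Faure, J. Sj\"ostrand, Upper bound on the density of Ruelle resonances for Anosov flows, \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{GL} S. Gou\"ezel, C. Liverani, Banach spaces adapted to Anosov systems, \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem{Gui} C. Guillarmou, Invariant distributions and X-ray transform for Anosov flows, \emph{J. Differential Geom.} 105 (2017).
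\bibitem{GPSU} C. Guillarmou, G. P. Paternain, M. Salo, G. Uhlmann, The X-ray transform for connections in negative curvature, \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{GK} V. Guillemin, D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, \emph{Topology} 19 (1980).
\bibitem{HRSS} M. Had\v zi\'c, G. Rein, M. Schrecker, C. Straub, Damping versus oscillations for a gravitational Vlasov--Poisson system, \emph{Arch. Ration. Mech. Anal.} 249 (2025).
\bibitem{IN} A. D. Ionescu, Q.-H. Nguyen, Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D, arXiv:2609.28251.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium, \emph{Ann. PDE} 10 (2024).
\bibitem{Kli} W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov type, \emph{Ann. of Math.} 99 (1974).
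\bibitem{Liv} C. Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).
\bibitem{MeV} D. Merritt, M. Valluri, Chaos and mixing in triaxial stellar systems, \emph{Astrophys. J.} 471 (1996).
\bibitem{MV} C. Mouhot, C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011).
\bibitem{PW} B. Pausader, K. Widmayer, Stability of a point charge for the Vlasov--Poisson system: the radial case, \emph{Comm. Math. Phys.} 385 (2021).
\bibitem{Pla} J. F. Plante, Anosov flows, \emph{Amer. J. Math.} 94 (1972).
\bibitem{TZ} M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).
\end{thebibliography}

\end{document}
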